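\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{nonothm}{Theorem}
\newtheorem*{nonocor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{non}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ul}{\underline}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\Dzc}{D^{b}_{\mathrm{zc}}}
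\newcommand{\cten}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator*{\colim}{colim}

\title{A Riemann--Hilbert correspondence for prismatic F-gauges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We recover the derived category of Zariski-constructible $\mathbf{Z}/p^r$-sheaves on the generic fibre of a $p$-adic formal scheme by inverting $v_1$ on a category of prismatic F-gauges. The formal scheme may be arbitrarily singular, and no stratification is fixed.

\tableofcontents

\section*{Introduction}

A theory of coefficients has to contain more than local systems, since the direct image along a proper map is in general only constructible. For syntomic cohomology the coefficients are the prismatic F-gauges of Drinfeld and Bhatt--Lurie \cite{Bha22}, and Kipp \cite{Kip26} has placed them in a six-functor formalism. He also studies its \'etale locus, obtained by inverting the class $v_1$. The dualizable objects there are the lisse sheaves on the generic fibre, as in \cite{BS23}. He points out, however, that excision fails on this locus, so that it does not account for the other \'etale sheaves. In this text we show that F-gauges do account for all Zariski-constructible sheaves, and that excision holds, once $v_1$ is inverted on a suitable small category.

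Let $k$ be a perfect field of characteristic $p$, put $W=W(k)$ and $\Lambda=\mathbf{Z}/p^r$, and consider F-gauges modulo $p^r$. Write $v$ for the lift of $v_1^{p^{r-1}}$. We call an F-gauge on $X$ \emph{geometric} if it is obtained by finitely many cones, shifts and retracts from objects $h_*\Oh\{-n\}/p$, where $h\colon Y\to X$ has regular source. We call it \emph{constructible} if, in addition, the perfections of its fibres are almost spanned by Frobenius invariants, and these invariants form a Zariski-constructible complex (see \ref{def:cons}). Let $\Cons(X)$ be the resulting category and let $T$ be the \'etale realization.

\begin{nonothm}[\textbf{A}, see \ref{thm:RH}]
Let $X$ be a $p$-adic formal scheme of finite type over $W$.
\begin{itemize}
\item[(A)] Projective direct images preserve constructible F-gauges and commute with $T$. In particular, if $f\colon Y\to X$ is projective and $Y$ is regular, then $f_*\Oh$ is constructible with realization $Rf_{\eta*}\Lambda$.
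\item[(B)] The \'etale realization induces an equivalence
$$\Cons(X)[v^{-1}]^{\natural}\simeq \Dzc(X_\eta,\Lambda),$$
where $\natural$ denotes idempotent completion.
\item[(C)] If $X$ is the completion of a proper $W$-scheme, the left-hand side is generated, as a thick subcategory, by the objects $f_*\Oh/p$ with $f\colon Y\to X$ projective and $Y$ regular.
\end{itemize}
\end{nonothm}

Thus every Zariski-constructible complex is a summand of the realization of a geometric F-gauge, with no condition on its ramification. All maps and extensions between realizations of constructible F-gauges become syntomic after multiplication by a power of $v$.

\begin{nonocor}
The categories $\Cons(X)[v^{-1}]^{\natural}$ satisfy Kashiwara's lemma for arbitrary closed immersions. They do not change under admissible blow-ups or nilpotent thickenings.
\end{nonocor}

The objects $f_*\Oh$ are not perfect. For a point of the affine line, one already gets the functions on a prismatic envelope. The main work is therefore a comparison theorem for maps \emph{out of} a large F-gauge. Admissibility in the next statement is the condition on fibres mentioned above, together with a cohomological bound (see \ref{def:adm}).

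\begin{nonothm}[\textbf{B}, see \ref{thm:comp}]
Let $Y$ be regular and let $e\le\dim Y$ be the largest fibre dimension of $\Omega^1_{Y_k/k}$. For every admissible F-gauge $E$ of weights $\ge e+2$, the map
$$\RHom_{Y^{\mathrm{syn}}}(E,\Oh)\to\RHom_{Y_\eta}(TE,\Lambda)$$
is an isomorphism. In particular, for every projective $h\colon Z\to Y$ and every $n\ge e+2$,
$$\RHom_{Y^{\mathrm{syn}}}(h_*\Oh,\Oh\{n\})\simeq\RHom_{Y_\eta}(Rh_{\eta*}\Lambda,\Lambda(n)).$$
\end{nonothm}

The last formula says that the syntomic Borel--Moore homology of an arbitrarily singular $Z$ is \'etale in large twists.

Let us compare this with earlier work. For $E=\Oh\{-n\}$, the comparison on regular schemes is due to Bhatt--Mathew \cite{BM23}. For $E$ perfect and $Y$ smooth over $\Zp$ it is due to Hauck \cite[Theorem 4.0.1]{Hau25}, with the same bound. The closest result to Theorem A is the prismatic Riemann--Hilbert correspondence of Pentland \cite{Pen26}. It allows $\Zp$-coefficients and describes the sheaves which are constructible along a fixed normal crossings stratification. Pentland also suggests reaching all Zariski-constructible sheaves through alterations. Descriptions of \'etale sheaves by Frobenius modules go back to \cite{EK04} and \cite{BL19} in characteristic $p$, and exist over perfectoid spaces by \cite{Man22}. Our \S\ref{sub:phi} is a variant of the latter. The new step is to pass from perfectoid rings back to F-gauges.

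This step has two ingredients. First, on an affine quasisyntomic formal scheme, the gauge underlying any effective F-gauge modulo $p$ is built from line bundles by colimits. The F-smoothness of regular rings \cite{BM23} can therefore be applied with arbitrary coefficients. Second, against such test objects, the map from the structure sheaf to its perfection is an isogeny, by an argument modelled on Tate's normalized traces.

We only treat torsion coefficients. We do not claim that arbitrary pullbacks or tensor products of F-gauges preserve $\Cons$.

\subsection*{Organization of the text}
Section \ref{sec:rec} fixes notation for F-gauges. Section \ref{sec:real} constructs the \'etale realization of non-perfect F-gauges. We prove Theorem B in Section \ref{sec:comp} and Theorem A in Section \ref{sec:RH}.

\subsection*{Notations and conventions}
\begin{itemize}
\item Categories are $\infty$-categories. Modules, quotients, tensor products and completions are derived, and degrees are cohomological. Large sites are cut off at a suitable cardinal, as in \cite{Sch17}.
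\item Formal schemes called $X,Y,Z,U$ are quasi-compact and topologically of finite type over $W$. We put $K=W[1/p]$. The word \emph{regular} includes flatness over $W$, and \emph{projective} means projective locally on the target.
\item A subcategory is \emph{localizing} if it is stable and closed under colimits. Colimits of complete objects are completed.
\end{itemize}

\section{F-gauges up to isogeny}\label{sec:rec}

\subsection{Recollections on F-gauges}

References for this subsection are \cite[\S\S5.5, 6.1]{Bha22} and \cite[\S3]{MM25}.

\begin{non}[\textbf{Gauges}]
For a semiperfectoid animated ring $S$, let $A(S)=\Prism_S/p^r$, let $I$ be its Hodge--Tate ideal, and let $N^\bullet(S)$ be its Nygaard filtration. The Frobenius is a filtered map $\varphi\colon N^\bullet\to I^\bullet$, where the target is indexed by all integers.

A \emph{crystal} on $X$ is a cartesian system of $I$-complete $A(S)$-modules, for $\Spf S\to X$. A \emph{gauge} is a cartesian system of $I$-complete filtered $N^\bullet(S)$-modules. A gauge $E$ gives two crystals
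$$\ul E=\colim_{i\to-\infty}\Fil^iE,\qquad j_{HT}^*E=\Fil^0(E\cten_{N^\bullet,\varphi}I^\bullet).$$
An \emph{F-gauge} is a gauge with an isomorphism $j_{HT}^*E\simeq\ul E$. These categories satisfy Zariski and quasisyntomic descent. We write $\Oh$ for the unit and put $\Ob=\Oh\otimes_\Lambda\Fp$. This is the object called $\Oh/p$ in the introduction.
\end{non}

\begin{non}[\textbf{Weights}]
A gauge has \emph{weights $\ge a$} if $\gr^iE(S)=0$ for all $i<a$ and all $S$. For example, $\Oh\{-n\}$ has weights $\ge n$. A gauge is \emph{effective} if it has weights $\ge0$. An effective F-gauge has a Frobenius
$$\varphi_E\colon \ul E=\Fil^0E\to\varphi_*j_{HT}^*E\simeq\varphi_*\ul E.$$
We say $E$ is \emph{bounded above} if there is a $c$ such that $\ul E(S)\in D^{\le c}$ for all perfectoid $S$.
\end{non}

\begin{non}[\textbf{Direct images}]\label{non:push}
For $h\colon Z\to X$, let $h_*$ be the right adjoint of $h^*$. It commutes with twists and with restriction to open subsets. By the K\"unneth formula, $(h_*\Oh)(S)$ is the Nygaard filtered derived prismatic cohomology of the derived fibre product $Z\times_X\Spf S$. So $h_*\Oh$ is effective. It is bounded above by the Hodge--Tate comparison: for a quotient of a polynomial ring in $d$ variables over a perfectoid ring, all the complexes $\wedge^jL[-j]$ lie in $D^{\le d}$.
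\end{non}

\subsection{Isogenies}

\begin{non}[\textbf{The class $v_1$}]\label{non:v}
Suppose $r=1$ and put $\V=\Oh\{1-p\}$. The class $v_1$ is a map of F-gauges $v\colon\V\to\Oh$. On $p$-torsionfree quasiregular semiperfectoid rings it identifies $\ul\V$ with $I$, and $I\subset N^p$ \cite[\S2.2]{BM23}. On filtrations, $v$ is the composite
$$\Fil^i\V=I\otimes N^{i-p+1}\to I\otimes N^{i-p}\to N^i.$$
For general $r$, the $p^{r-1}$-th power of a local lift of $v_1$ does not depend on the lift. It defines $v\colon\V\to\Oh$, where now $\V=\Oh\{-p^{r-1}(p-1)\}$.
\end{non}

\begin{non}
Let $\mathcal{C}$ be a stable category of F-gauges which is closed under $\V\otimes-$. We write $\mathcal{C}[v^{-1}]$ for its Verdier quotient by the cones of the maps $\V\otimes E\to E$. The mapping complexes of this quotient are
$$\RHom(E,F)[v^{-1}]:=\colim_m\RHom(\V^m\otimes E,F).$$
\end{non}

\section{The \'etale realization}\label{sec:real}

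\subsection{Frobenius modules}\label{sub:phi}

Fix a strictly totally disconnected perfectoid space $\Spa(B,B^+)$ over $\mathbf{Q}_p$. Put $P=W_r(B^{\flat+})=A(B^+)$ and $\xi=[p^\flat]$. Almost mathematics refers to the ideal $\m=(\xi^{1/p^\infty})$. Let $\Lambda_B$ be the ring of locally constant $\Lambda$-valued functions on $\Spa(B,B^+)$.

\begin{non}
A \emph{$\varphi$-module} is a $\xi$-complete $P$-module $M$ with a map $\varphi_M\colon M\to\varphi_*M$. Mapping complexes are given by
$$\RHom_\varphi(M,M')=\fib\big(\RHom(M,M')\to\RHom(M,\varphi_*M')\big),\qquad g\mapsto\varphi_{M'}g-g\varphi_M.$$
We write $\xi^mM$ for the $\varphi$-module $(\xi^m)\otimes M$, and we put
$$M_\perf=\colim_j\varphi_*^jM,\qquad T(M)=\fib\big(\varphi_M-1\colon M[1/\xi]\to M[1/\xi]\big).$$
Note that $T(M)=\colim_m\RHom_\varphi(\xi^mP,M)$. By Artin--Schreier--Witt theory, $T(P)=\Lambda_B$.
\end{non}

\begin{defn}
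A $\varphi$-module is \emph{negligible} if it lies in the localizing subcategory generated by the modules on which $\varphi_M$, or some power of $\xi$, is null-homotopic. It is \emph{admissible} if it lies in the localizing subcategory generated by $P$ and the negligible modules.
\end{defn}

\begin{lem}\label{lem:phi}
Let $M$ be a $\varphi$-module.
\begin{itemize}
\item[(a)] The functor $T$ preserves colimits and kills negligible modules. Moreover $T(M)\simeq\RHom_\varphi(\m,M_\perf)$.
\item[(b)] If $M$ is admissible, then $\m\cten_{\Lambda_B}T(M)\to M_\perf$ is an almost isomorphism. Conversely, $M$ is admissible if $M_\perf$ is almost isomorphic, as a $\varphi$-module, to $P\cten_{\Lambda_B}L$ for some $\Lambda_B$-module $L$.
\item[(c)] Admissible modules are stable under tensor products and under base change in $B$, and on them $T$ commutes with both operations.
\item[(d)] If $M$ is admissible, then $T$ induces an isomorphism
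$$\colim_m\RHom_\varphi(\xi^mM,P)\simeq\RHom_{\Lambda_B}(T(M),\Lambda_B).$$
\end{itemize}
\end{lem}

\begin{proof}
We make three observations.
\begin{itemize}
\item For $m\ge1$ the Frobenius of $\xi^mM/\xi^{m+1}M$ is null, because $pm\ge m+1$.
\item The Frobenius of the cone of $M\to\varphi_*M$ is null. Hence $M\to M_\perf$ has negligible cone.
\item If $\varphi_M$ is null and $\varphi_{M'}$ is invertible, then $\RHom_\varphi(M,M')=0$.
\end{itemize}

(a) By the first observation and completeness, $\varphi-1$ is invertible on $\xi M$. So $T(M)$ is the fibre of $\varphi-1$ on $M[1/\xi]/\xi M$, and this preserves colimits. As $T$ kills both kinds of generators, it kills all negligible modules. The three observations now give
$$T(M)=T(M_\perf)=\RHom_\varphi(\xi P,M_\perf)=\RHom_\varphi((\xi P)_\perf,M_\perf),$$
and $(\xi P)_\perf=\m$.

(b) The first claim can be checked on generators. It is clear for $P$ and when $\varphi_M$ is null. If $\xi^c$ is null on $M$, then $\xi^{c/p^j}$ is null on $\varphi_*^jM$, so $M_\perf$ is almost zero. For the converse, note that an almost zero module is a $P/\m$-module and hence negligible.

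(c) Negligible modules form a tensor ideal which is preserved by base change. So the claims reduce to $M=P$.

(d) By the first and third observations, the source equals $\RHom_\varphi(\xi M,P)$. Hence both sides send colimits to limits. Both vanish on the two kinds of negligible generators, and both are $\Lambda_B$ for $M=P$.
\end{proof}

\subsection{Admissible F-gauges}

\begin{non}[\textbf{Sheaves on the generic fibre}]\label{non:sheaves}
Let $\Ss(X)$ be the category of strictly totally disconnected spaces $\Spa(B,B^+)\to X_\eta$. It is a basis for the v-topology. We consider presheaves $\F$ on $\Ss(X)$ of modules over $B\mapsto\Lambda_B$. Restriction along $f\colon X'\to X$ has the right adjoint
$$(f_*\F)(B)=\lim_{\Spa(B',B'^+)\to X'_B}\F(B'),\qquad X'_B=X'_\eta\times_{X_\eta}\Spa(B,B^+).$$
We say $\F$ is \emph{cartesian} if it commutes with base change in $\Lambda_B$. By \cite[\S\S14--15]{Sch17}, the cartesian presheaves are the \'etale complexes on the diamond of $X_\eta$ whose restriction to each $\Spa(B,B^+)$ comes from $\pi_0$. They contain $\Dzc(X_\eta,\Lambda)$ as a full subcategory.

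We use two results of Bhatt--Hansen \cite[\S3]{BH22}. The category $\Dzc(X_\eta,\Lambda)$ is generated, as a thick subcategory, by the sheaves $g_*\Fp$ with $g$ finite. Proper direct images preserve Zariski-constructibility. We also use that analytification commutes with proper direct images of torsion sheaves \cite[Theorem 3.7.2]{Hub96}.
\end{non}

\begin{defn}\label{def:adm}
The \emph{\'etale realization} of an effective F-gauge $E$ on $X$ is the presheaf $TE\colon B\mapsto T(\ul E(B^+))$ on $\Ss(X)$. We call $E$ \emph{admissible} if it is effective and bounded above, and all the $\varphi$-modules $\ul E(B^+)$ are admissible.
\end{defn}

\begin{rem}\label{rem:adm}
Admissible F-gauges form a thick subcategory which is stable under pullback, and their realizations are cartesian by \ref{lem:phi}(c). Admissibility is Zariski local on $X$, because open covers of $\Spa(B,B^+)$ split.

A compatible system of $p$-power roots of unity in $B$ gives a map $\Oh\{-1\}\to\Oh$ over $B^+$, and a power of $\xi$ kills the cokernel on underlying modules \cite[\S2.6]{BL22}. So negative twists preserve admissibility, we have $T(E\{-1\})=(TE)(-1)$, and $T$ inverts $v$.
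\end{rem}

\subsection{Direct images}

Let $\G'(X)$ be the thick subcategory of F-gauges generated by the objects $h_*\Ob\{-n\}$, for all $h\colon Z\to X$ and $n\ge0$. Let $\G(X)\subset\G'(X)$ be generated by those with $Z$ regular. Its objects are the \emph{geometric} F-gauges. Both classes are stable under all direct images and under restriction to open subsets. By \ref{non:push}, their objects are effective and bounded above.

\begin{prop}\label{prop:push}
Let $f\colon X'\to X$ be a morphism and let $F\in\G'(X')$.
\begin{itemize}
\item[(a)] The natural map $Tf_*F\to f_*TF$ is an isomorphism.
\item[(b)] Suppose that $f$ is projective, $F$ is admissible and $TF\in\Dzc(X'_\eta,\Lambda)$. Then $f_*F$ is admissible and $Tf_*F=Rf_{\eta*}TF\in\Dzc(X_\eta,\Lambda)$.
\end{itemize}
\end{prop}

\begin{proof}
We claim that for every $B$ the map
$$(\ast)\qquad \ul{f_*F}(B^+)_\perf\to\lim_{\Spa(B',B'^+)\to X'_B}\ul F(B'^+)_\perf$$
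is an almost isomorphism.

Suppose first that $F=\Ob$. Using a finite affine cover, we may replace $X'\times_X\Spf B^+$ by an affine $\Spf R$. By \cite[Proposition 8.5 and \S8.2]{BS22}, the source depends only on $\pi_0R$ and is the arc cohomology of the tilted structure sheaf. Adjoin $p$-power roots of generators of $\pi_0R$, and take the perfectoidization of the \v{C}ech nerve. Its tilt computes this arc cohomology. Its generic fibre is the \v{C}ech nerve of a v-cover by an affinoid perfectoid space. So its tilt also computes $R\Gamma_v(X'_B,\Oh^{\flat+})$ up to almost isomorphism \cite[Proposition 8.8]{Sch17}, and this is the target of $(\ast)$ up to almost isomorphism.

The case $F=\Ob\{-n\}$ follows from \ref{rem:adm}. Applying that case to $h$ and to $fh$ gives the case $F=h_*\Ob\{-n\}$. This proves the claim. Assertion (a) follows by applying $\RHom_\varphi(\m,-)$.

For (b) we may assume that $X$ is affine. Put $\F=TF$. By $(\ast)$ and \ref{lem:phi}(b), admissibility will follow if
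$$P\cten_{\Lambda_B}R\Gamma_v(X'_B,\F)\to R\Gamma_v\big(X'_B,W_r(\Oh^{\flat+})\cten_\Lambda\F\big)$$
is an almost isomorphism. We show this for every $\F\in\Dzc(X'_\eta,\Lambda)$. By \ref{non:sheaves} we may take $\F=g_*\Fp$ with $g$ finite, which is algebraic by GAGA. We may check the assertion modulo $\xi$ and on stalks over $\pi_0\Spa(B,B^+)$. At a component $\Spa(C,C^+)$ the map becomes
$$C^+/p\otimes R\Gamma(X'_C,\F)\to R\Gamma(X'_C,\Oh^+/p\otimes\F).$$
This is an almost isomorphism by the primitive comparison theorem for constructible sheaves on proper schemes \cite[Theorem 3.13]{Sch13}.

Finally, $f_*\F=Tf_*F$ is now known to be cartesian, hence \'etale. By adjunction it is the \'etale direct image $Rf_{\eta*}\F$.
\end{proof}

\section{The comparison theorem on regular formal schemes}\label{sec:comp}

\subsection{The statement}

Let $Y$ be regular and let $e$ be the largest fibre dimension of $\Omega^1_{Y_k/k}$. This section is devoted to the following result.

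\begin{thm}\label{thm:comp}
Let $E$ be an F-gauge on $Y$ of weights $\ge e+2$.
\begin{itemize}
\item[(1)] The map $\RHom(E,\Oh)\to\RHom(E,\Oh)[v^{-1}]$ is an isomorphism.
\item[(2)] If $E$ is admissible, then $T\colon\RHom(E,\Oh)\to\RHom(TE,\Lambda)$ is an isomorphism.
\end{itemize}
The same holds with $\Ob$ and $\Fp$ in place of $\Oh$ and $\Lambda$.
\end{thm}

\begin{cor}
If $h\colon Z\to Y$ is projective and $n\ge e+2$, then
$$\RHom(h_*\Oh,\Oh\{n\})\simeq\RHom(Rh_{\eta*}\Lambda,\Lambda(n)).$$
\end{cor}

\begin{proof}
By \ref{prop:push}, the theorem applies to $E=h_*\Oh\{-n\}$.
\end{proof}

\begin{rem}
The bound cannot be lowered in general. For $Y=\Spf\Zp$ we have $e=0$, and in twist $1$ the map on $H^1$ is the proper inclusion $\Zp^\times/p^r\subset\mathbf{Q}_p^\times/p^r$.
\end{rem}

\begin{non}[\textbf{Reductions}]
As $\Oh$ is an iterated extension of copies of $\Ob$, it is enough to treat the target $\Ob$. The functor $-\otimes_\Lambda\Fp$ preserves weights and admissibility, and it commutes with $T$ by \ref{lem:phi}(a). By adjunction we may therefore assume $r=1$. By Zariski descent we may assume $Y=\Spf R$. We make both assumptions for the rest of the section.

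Let $R\to S^0$ be obtained by adjoining $p$-power roots of $p$ and of finitely many topological generators. Let $S^\bullet$ be its completed \v{C}ech nerve. Its terms are $p$-torsionfree and quasiregular semiperfectoid. We view $A$, $I^j$ and $N^i$ as discrete cosimplicial objects by evaluating on $S^\bullet$. Gauges and crystals on $Y$ are then cartesian cosimplicial modules. Note that $\varphi^*I=I^p$, that $\gr^0N=S^\bullet/p$, and that $I$ acts by zero on $\gr^\bullet N$.
\end{non}

Regularity enters only through the next lemma.

\begin{lem}\label{lem:segal}
For $i\ge e+1$ and $j\in\mathbf{Z}$, the map $\varphi\colon\Tot(I^j\otimes N^i)\to\Tot(I^{pj+i})$ is an isomorphism.
\end{lem}

\begin{proof}
Regular rings are F-smooth \cite[\S4]{BM23}. This means that the Nygaard filtration on each twist $\Prism_R\{n\}$ is complete, and that the fibre $Q_i$ of $\varphi_i\colon\gr^i_{\mathcal{N}}\Prism_R\to\overline{\Prism}_R\{i\}$ has $p$-complete Tor-amplitude in degrees $\ge i+2$.

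The source and target of $\varphi_i$ are fibres of maps between complexes filtered by the $L\Omega^j_R[-j]$ \cite[\S4.7 and Remark 5.5.8]{BL22}. Locally, the cotangent complex of $R/p$ is a two-term complex of free modules whose term in degree $0$ has rank $\le e$. Hence $L\Omega^j_{R/p}[-j]\in D^{\le e}$, and $Q_i/p\in D^{\le e+2}$. So $Q_i=0$ for $i\ge e+1$.

Now filter the two sides of the map in the lemma by $i$. Both filtrations are complete, since $I^j\simeq A\{j(1-p)\}$. The invertible module $I\otimes\gr^0N$ descends to $R/p$. On graded pieces, our map is the tensor product of $\varphi_i/p$ with the $j$-th power of this invertible $R/p$-module. So it is an isomorphism.
\end{proof}

\subsection{Cellularity}

Let $G_{i,j}=I^j\otimes N^{\bullet-i}$. This is a gauge of weights $\ge i$, and
$$\RHom(G_{i,j},E)=\Tot(I^{-j}\otimes\Fil^iE),\qquad \ul G_{i,j}=I^j,\qquad j_{HT}^*G_{i,j}=I^{pj-i}.$$
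Let $\mathcal{L}_a$ be the localizing subcategory of gauges generated by the $G_{i,j}$ with $i\ge a$. Let $\mathcal{L}$ be the localizing subcategory of crystals generated by the $I^j$.

\begin{prop}\label{prop:cell}
If $E$ is an F-gauge of weights $\ge a$, then its underlying gauge lies in $\mathcal{L}_a$. In particular $\ul E\in\mathcal{L}$.
\end{prop}

\begin{proof}
The inclusion of $\mathcal{L}_a$ has a right adjoint. So there is a cofibre sequence of gauges $E'\to E\to Q$ with $E'\in\mathcal{L}_a$ and
$$\Tot(I^j\otimes\Fil^iQ)=0\qquad\text{for all }i\ge a\text{ and }j\in\mathbf{Z}.$$
The gauge $Q$ has weights $\ge a$. We show by induction on $i\ge a$ that $\gr^iQ=0$. The graded module $\gr^\bullet Q$ is cartesian over $\gr^\bullet N$. If it vanishes below $i$, then $\gr^iQ$ is cartesian over $\gr^0N=S^\bullet/p$. Its totalization is zero, so it vanishes by faithfully flat descent.

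Now $j_{HT}^*Q/I$ is obtained from $\gr^\bullet Q$ by a graded base change, so $j_{HT}^*Q=0$ by completeness. Using the F-gauge structure of $E$, we get
$$\ul E\simeq j_{HT}^*E\simeq j_{HT}^*E'\in\mathcal{L}.$$
We also have $\ul E'\in\mathcal{L}$, and hence $\ul Q\in\mathcal{L}$. But $\ul Q=\Fil^aQ$ is right orthogonal to $\mathcal{L}$. So $\ul Q=0$, and $Q=0$.
\end{proof}

\begin{non}\label{non:ab}
For F-gauges $E$ and $F$, let $H(E,F)$ be the mapping complex of the underlying gauges. Then
$$\RHom(E,F)=\fib\big(a-b\colon H(E,F)\to\RHom(\ul E,\ul F)\big),$$
where $a$ is induced by $j_{HT}^*$ and $b$ forgets the filtration. By \ref{lem:segal}, the map $H(G,\Oh)\to\RHom(j_{HT}^*G,A)$ is an isomorphism for $G=G_{i,j}$ with $i\ge e+1$, and so for all $G\in\mathcal{L}_{e+1}$. By \ref{prop:cell}, the map $a$ is therefore an isomorphism when $F=\Oh$ and $E$ has weights $\ge e+1$.
\end{non}

The next argument follows the one used in \cite{BM23} for Tate twists.

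\begin{proof}[Proof of \ref{thm:comp}(1)]
Put $E_1=\V\otimes E$, which has weights $\ge e+p+1$. It suffices to show that $v\colon\RHom(E_1,\V)\to\RHom(E_1,\Oh)$ is an isomorphism. Let $\bar a$ and $\bar b$ be the maps induced by $a$ and $b$ on the cofibres of $v$. By \ref{non:ab}, $\bar a$ is an isomorphism. We show that $\bar b$ is null.

By \ref{non:v}, the map $v$ factors through the gauge $G_{p,1}$, and $\V\to G_{p,1}$ is an isomorphism on underlying crystals. So $\bar b$ factors through the cofibre of
$$H(E_1,G_{p,1})\to H(E_1,\Oh).$$
Both $E_1\otimes G_{p,1}^{-1}$ and $E_1$ lie in $\mathcal{L}_{e+1}$. By \ref{non:ab}, this map can be computed after applying $j_{HT}^*$. But $j_{HT}^*$ turns $G_{p,1}\to\Oh$ into an isomorphism, since $\varphi^*I=I^p$. So the cofibre is zero.
\end{proof}

\subsection{Passage to the perfection}

Here we work with all $I$-complete cosimplicial $A$-modules, cartesian or not. Put $A_\perf=\colim_k\varphi_*^kA$. Fix a crystal $M\in\mathcal{L}$, and consider the exact functor
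$$h(Q)=\colim_m\RHom(I^m\otimes M,Q).$$
Since $M$ is not compact, $h$ need not commute with the colimit that defines $A_\perf$. We will therefore need a bound which is uniform in $k$.

\begin{prop}\label{prop:perf}
The maps $h(A)\to h(\varphi_*A)$ and $h(A)\to h(A_\perf)$ are isomorphisms.
\end{prop}

\begin{proof}
Call a map an \emph{$\mathcal{L}$-equivalence} if it induces isomorphisms on $\Tot(I^j\otimes-)$ for all $j$. The functor $h$ inverts $\mathcal{L}$-equivalences, and it inverts the maps $I\otimes Q\to Q$.

Tensoring with $I^j$ preserves $\mathcal{L}$-equivalences. So does $\varphi_*$, since $I^j\otimes\varphi_*Q=\varphi_*(I^{pj}\otimes Q)$. A direct sum of $\mathcal{L}$-equivalences between objects of $D^{\ge0}$ is again one. Indeed, this may be checked modulo $I$, where $\Tot$ commutes with sums that are uniformly bounded below.

Put $n=e+1$ and $m_k=n(p^k-1)/(p-1)$, so that $m_k\le np^k$. We construct modules $J_k\in D^{\ge0}$ and maps
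$$A\xleftarrow{\ \alpha_k\ }J_k\xrightarrow{\ \beta_k\ }\varphi_*^kI^{m_k}$$
such that $\beta_k$ is an $\mathcal{L}$-equivalence and $\varphi^k\alpha_k\simeq\iota\beta_k$, where $\iota$ is the inclusion into $\varphi^k_*A$. Start with $J_0=A$, and put
$$J_{k+1}=N^n\times_{\varphi_*I^n}\varphi_*(I^n\otimes J_k),$$
using the maps $\varphi$ and $\varphi_*(I^n\otimes\alpha_k)$. Let $\alpha_{k+1}$ be the first projection followed by $N^n\subset A$. Let $\beta_{k+1}$ be the second projection followed by $\varphi_*(I^n\otimes\beta_k)$; note that $m_{k+1}=m_k+np^k$. The second projection is an $\mathcal{L}$-equivalence by \ref{lem:segal}. Both required properties follow by induction.

The section $1$ of $I^{-n}\otimes\varphi_*^kI^{m_k}$ lifts along $\beta_k$. This gives a map $\gamma_k\colon I^n\to J_k$. The composite $\alpha_k\gamma_k$ is an element $g\in H^0\Tot(I^{-n})$ with $\varphi^k(g)=1$. Now $\varphi$ is injective on each $H^0\Tot(I^j)$, by \ref{lem:segal} and the inclusion $I^j\subset I^{j-n}\otimes N^n$. So $g=1$, and $\alpha_k\gamma_k$ is the inclusion $I^n\subset A$.

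Take direct sums over $k\ge 0$:
$$\bigoplus I^n\xrightarrow{\ \gamma\ }\bigoplus J_k\xrightarrow{\ \alpha\ }\bigoplus A\xrightarrow{\ \Phi=\oplus\varphi^k\ }\bigoplus\varphi_*^kA.$$
The functor $h$ inverts $\alpha\gamma$. It inverts the $\mathcal{L}$-equivalence $\oplus\beta_k$. It also inverts $\oplus\iota$, because
$$I^n\otimes\varphi_*^kA\subset\varphi_*^kI^{m_k}\subset\varphi_*^kA$$
with $n$ independent of $k$. So $h$ inverts $\Phi\alpha$. It follows that $h(\alpha)$ and $h(\Phi)$ are isomorphisms.

The summand $k=1$ of $\Phi$ gives the first assertion. For the second, write $A$ and $A_\perf$ as mapping telescopes. This exhibits the cone of $A\to A_\perf$ as the cone of an endomorphism of the cone of $\Phi$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of \ref{thm:comp}(2)]
Put $E_m=\V^m\otimes E$, so that $\ul E_m=I^m\otimes\ul E$. Define $\RHom_\varphi$ for cosimplicial modules by the formula of \S\ref{sub:phi}. By (1), it suffices to show that each of the maps
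\begin{align*}
\colim_m\RHom(E_m,\Oh)
&\xrightarrow{(i)}\colim_m\RHom_\varphi(\ul E_m,A)\\
&\xrightarrow{(ii)}\colim_m\RHom_\varphi(\ul E_m,A_\perf)\\
&\xrightarrow{(iii)}\RHom(TE,\Fp)
\end{align*}
is an isomorphism. The last map is described below.

(i) The target is the colimit of the fibres of
$$a'-b'\colon\RHom(\ul E_m,A)\to\RHom(\ul E_m,\varphi_*A),$$
where $a'$ composes with the Frobenius of $A$ and $b'$ with that of $\ul E_m$. With $a,b$ as in \ref{non:ab}, we have $a'b\simeq b'a$, and the map (i) is induced by the pair $(b,b')$. In the colimit, $a$ is an isomorphism by \ref{non:ab}, and $a'$ is one by \ref{prop:cell} and \ref{prop:perf}.

Up to a shift, the cone of (i) is the cone of the difference of two maps $\operatorname{cone}(b)\to\operatorname{cone}(b')$. The first is induced by $(a,a')$ and is an isomorphism. The second is induced by $(b,b')$. It is null, since the square defining it has the identity as a diagonal filler. So (i) is an isomorphism.

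(ii) This follows from \ref{prop:cell} and \ref{prop:perf}, as $A_\perf\simeq\varphi_*A_\perf$.

(iii) For a perfectoid $R$-algebra $R'$, put
$$\mathcal{H}(R')=\colim_m\RHom_\varphi(\ul E_m(R'),R'^\flat).$$
These complexes are uniformly bounded below, because $E$ is bounded above. So the colimit over $m$ commutes with the totalizations below.

We have $A_\perf=(S^\bullet_\perfd)^\flat$ by \cite[\S\S7--8]{BS22}. Hence the source of (iii) is $\Tot\mathcal{H}(S^\bullet_\perfd)$. The functor $\mathcal{H}$ inverts almost isomorphisms of perfectoid rings. In particular it does not change if $R'$ is replaced by the integral closure of its image in $R'[1/p]$. By the almost acyclicity of $\Oh^{\flat+}$ \cite[Proposition 8.8]{Sch17}, it is a v-sheaf on affinoid perfectoid spaces over $Y_\eta$. It is hypercomplete, being bounded below.

The generic fibre of $S^\bullet_\perfd$ is the \v{C}ech nerve of a v-cover of $Y_\eta$. We obtain
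$$\Tot\mathcal{H}(S^\bullet_\perfd)\simeq\lim_{\Ss(Y)}\mathcal{H}(B^+)\simeq\lim_{\Ss(Y)}\RHom_{\Lambda_B}(TE(B),\Lambda_B)\simeq\RHom(TE,\Fp).$$
The middle isomorphism is \ref{lem:phi}(d), and the last one holds because $TE$ is cartesian. This defines (iii).

The composite of (i), (ii) and (iii) evaluates a map on each $B^+$ and takes Frobenius invariants. So it is the map induced by $T$.
\end{proof}

\section{The Riemann--Hilbert correspondence}\label{sec:RH}

\subsection{Constructible F-gauges}

We return to arbitrary $r$ and $X$.

\begin{defn}\label{def:cons}
An F-gauge $F$ on $X$ is \emph{constructible} if it is geometric and admissible and $TF\in\Dzc(X_\eta,\Lambda)$. These objects form a thick subcategory $\Cons(X)\subset\G(X)$.
\end{defn}

\begin{thm}\label{thm:RH}
The following hold.
\begin{itemize}
\item[(A)] If $f\colon X'\to X$ is projective, then $f_*$ sends $\Cons(X')$ to $\Cons(X)$, and $Tf_*\simeq Rf_{\eta*}T$. If $X'$ is regular, then $\Oh\in\Cons(X')$.
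\item[(B)] The functor $T\colon\Cons(X)[v^{-1}]^\natural\to\Dzc(X_\eta,\Lambda)$ is an equivalence.
\item[(C)] If $X$ is the completion of a proper $W$-scheme, the source of this functor is generated, as a thick subcategory, by the $f_*\Ob$ with $f\colon Y\to X$ projective and $Y$ regular.
\end{itemize}
\end{thm}

Assertion (A) follows from \ref{prop:push}. Full faithfulness in (B) is a special case of the next statement.

\begin{prop}\label{prop:ff}
If $E$ is admissible and $F$ is geometric, then
$$\RHom(E,F)[v^{-1}]\simeq\RHom(TE,TF).$$
\end{prop}

\begin{proof}
We may assume $F=h_*\Ob\{-n\}$, with $h\colon Y\to X$ and $Y$ regular. Replace $E$ by $\V^m\otimes E\{n\}$ for large $m$. By \ref{rem:adm}, this reduces us to the case where $n=0$ and $E$ has large weights. By adjunction and \ref{prop:push}(a), the map becomes
$$\RHom(h^*E,\Ob)[v^{-1}]\to\RHom(Th^*E,\Fp).$$
This is an isomorphism by \ref{thm:comp}.
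\end{proof}

\subsection{Essential surjectivity}

\begin{non}\label{non:real}
Call $\F\in\Dzc(X_\eta,\Lambda)$ \emph{realizable} if it is a retract of $TF$ for some $F\in\Cons(X)$. By \ref{prop:ff}, the objects $TF$ are closed under cones. So realizable complexes form a thick subcategory. It is preserved by projective direct images.

If $\F$ is realizable, then $\F\oplus\F[1]$ is itself of the form $TF$. Indeed, by a trick of Thomason, it is the cone of the complementary idempotent.
\end{non}

Regular alterations are available for schemes of finite type over $W$. We can algebraize only locally, so we need to glue.

\begin{lem}\label{lem:glue}
Realizability is Zariski local on $X$.
\end{lem}

\begin{proof}
By induction, assume $X=U_1\cup U_2$ and that $\F$ is realizable over both opens. Put $U_{12}=U_1\cap U_2$, and write $j_1,j_2,j_{12}$ for the inclusions into $X$. After replacing $\F$ by $\F\oplus\F[1]$, we have $\F|_{U_i}\simeq TF_i$ with $F_i\in\Cons(U_i)$.

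By \ref{prop:ff}, after twisting $F_1$ by a power of $\V$, the resulting isomorphism over $U_{12}$ lifts to a map $u\colon F_1|_{U_{12}}\to F_2|_{U_{12}}$. Its fibre $Q$ is constructible and has $TQ=0$. By \ref{prop:ff} again, the map $v^m\colon\V^m\otimes Q\to Q$ is null for some $m$. Put
$$F=\fib\big(j_{1*}F_1\oplus j_{2*}F_2\xrightarrow{(u,-1)}j_{12*}(F_2|_{U_{12}})\big)\in\G(X).$$
By \ref{prop:push}(a) and Mayer--Vietoris, $TF\simeq\F$.

It remains to see that $F$ is admissible. We have $F|_{U_1}\simeq F_1$. The fibre of $F|_{U_2}\to F_2$ is the direct image of $Q$ along $U_{12}\subset U_2$. It is killed by $v^m$, so its values on the rings $B^+$ are negligible. Hence $F$ is admissible on both opens.
\end{proof}

\begin{lem}\label{lem:alt}
Let $\mathcal{X}$ be a separated $W$-scheme of finite type and let $g$ be a finite morphism with target $\mathcal{X}_K$. Then $g_*\Fp$ lies in the thick subcategory generated by the $Rf_{K*}\Fp$, where $f\colon\mathcal{Y}\to\mathcal{X}$ is projective and $\mathcal{Y}$ is regular.
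\end{lem}

\begin{proof}
By de Jong's theorem \cite[Theorem 6.5]{dJ96}, every proper $\mathcal{X}_K$-scheme receives a surjection from the generic fibre of such a $\mathcal{Y}$. So the source of $g$ has a proper hypercover whose terms are such generic fibres \cite[\S6.2]{Del74}. By cohomological descent, $g_*\Fp=\Tot Rf_{\bullet K*}\Fp$.

The partial totalization $\Tot_n$ lies in the thick subcategory in question. The fibre $\mathcal{K}_n$ of $g_*\Fp\to\Tot_n$ is a constructible complex in $D^{\ge n}$. Write $\mathbf{D}$ for Verdier duality with $\Fp$-coefficients. Then
$$\RHom_{\Fp}(\mathcal{K}_n,g_*\Fp)=R\Gamma\big(\mathcal{X}_K,\mathbf{D}(\mathcal{K}_n\otimes\mathbf{D}g_*\Fp)\big).$$
The functor $\mathbf{D}$ has finite amplitude. So does $R\Gamma$, since $\mathrm{cd}_p(K)\le2$. Hence this complex has no $H^0$ for large $n$, and then $g_*\Fp$ is a retract of $\Tot_n$.
\end{proof}

\begin{proof}[Proof of \ref{thm:RH}(B) and (C)]
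We must show that every object of $\Dzc(X_\eta,\Lambda)$ is realizable.

First let $Z$ be flat over $W$ with smooth generic fibre. We claim that $\Fp$ is realizable on $Z$. By \ref{lem:glue} we may assume that $Z$ is affine. By Elkik's theorem \cite[Th\'eor\`eme 7]{Elk73}, it is then the completion of an affine $W$-scheme of finite type. Apply \ref{lem:alt} to this scheme with $g=\mathrm{id}$, and restrict to $Z_\eta$. By (A), each generator in that lemma becomes realizable. This proves the claim.

For general $X$, we may assume $X=\Spf R$ by \ref{lem:glue}. By \ref{non:sheaves}, it suffices to show that the analytification of $Rg_*\Fp$ is realizable for every projective morphism of schemes $g\colon V\to\operatorname{Spec}R[1/p]$. We argue by induction on $\dim V$, and may assume that $V$ is reduced.

The scheme $V$ is excellent of characteristic zero. So it has a regular blow-up $V'\to V$ with nowhere dense centre \cite{Tem08}. The blow-up triangle and the induction hypothesis reduce us to $V=V'$. Embed $V$ in some $\mathbf{P}^n_{R[1/p]}$, and let $Z$ be the completion of its closure in $\mathbf{P}^n_R$. Then $Z$ is projective over $X$ and flat over $W$, and its generic fibre is the smooth space $V^{\mathrm{an}}$. The claim and (A) now give (B).

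In the situation of (C), finite morphisms to $X_\eta$ are algebraic by GAGA. So (C) follows from (B), \ref{non:sheaves} and \ref{lem:alt}.
\end{proof}

\subsection{Consequences}

\begin{cor}
Let $f\colon X'\to X$ be projective, and consider
$$f_*\colon\Cons(X')[v^{-1}]^\natural\to\Cons(X)[v^{-1}]^\natural.$$
If $f$ induces a closed immersion on reduced generic fibres, then $f_*$ is fully faithful. Its image consists of the objects whose realization vanishes outside $X'_\eta$. In particular, $f_*$ is an equivalence for admissible blow-ups and for nilpotent thickenings.
\end{cor}

\begin{proof}
By \ref{thm:RH}, the functor is identified with the direct image of Zariski-constructible complexes along a closed immersion.
\end{proof}

Finally, we check that the correspondence includes the perfect F-gauges.

\begin{cor}
Let $E$ be an effective perfect F-gauge on a regular $Y$. Then $E$ is admissible, and $E\oplus E[1]$ becomes isomorphic to a geometric F-gauge after inverting $v$.
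\end{cor}

\begin{proof}
Let $M=\ul E(B^+)$. By \cite[\S3]{BS23}, the realization $TE$ is lisse, $T(M)$ is perfect over $\Lambda_B$, and $T(M)\otimes_{\Lambda_B}P[1/\xi]\simeq M[1/\xi]$. As $T(M)$ is compact, this isomorphism comes from a map of $\varphi$-modules $\xi^mP\otimes_{\Lambda_B}T(M)\to M$. Its cone is a perfect complex which vanishes after inverting $\xi$, so it is negligible. Hence $E$ is admissible.

The same applies to $\V^m\otimes E^\vee$ for large $m$. By \ref{lem:phi}(c) and \ref{prop:ff}, we get for every admissible $E'$ that
$$\RHom(E',E)[v^{-1}]\simeq\RHom(E'\otimes\V^m\otimes E^\vee,\Oh)[v^{-1}]\simeq\RHom(TE',TE).$$
By \ref{thm:RH} and \ref{non:real}, there is an $F\in\Cons(Y)$ with $TF\simeq TE\oplus TE[1]$. Then $F$ and $E\oplus E[1]$ represent the same functor on admissible F-gauges with $v$ inverted.
\end{proof}

\begin{thebibliography}{Man22}

\bibitem[Bha22]{Bha22} B.~Bhatt, \emph{Prismatic F-gauges}, lecture notes, Princeton, 2022.

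\bibitem[BH22]{BH22} B.~Bhatt and D.~Hansen, \emph{The six functors for Zariski-constructible sheaves in rigid geometry}, Compos. Math. 158 (2022).

\bibitem[BL19]{BL19} B.~Bhatt and J.~Lurie, \emph{A Riemann--Hilbert correspondence in positive characteristic}, Camb. J. Math. 7 (2019).

\bibitem[BL22]{BL22} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BM23]{BM23} B.~Bhatt and A.~Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi 11 (2023).

\bibitem[BS22]{BS22} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[BS23]{BS23} B.~Bhatt and P.~Scholze, \emph{Prismatic $F$-crystals and crystalline Galois representations}, Camb. J. Math. 11 (2023).

\bibitem[Del74]{Del74} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

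\bibitem[Elk73]{Elk73} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'ENS 6 (1973).

\bibitem[EK04]{EK04} M.~Emerton and M.~Kisin, \emph{The Riemann--Hilbert correspondence for unit $F$-crystals}, Ast\'erisque 293 (2004).

\bibitem[Hau25]{Hau25} M.~Hauck, \emph{An arithmetic \'etale-crystalline comparison with coefficients in crystalline local systems}, arXiv:2505.03294.

\bibitem[Hub96]{Hub96} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Kip26]{Kip26} N.~Kipp, \emph{A six-functor formalism for syntomic cohomology}, arXiv:2608.15744.

\bibitem[MM25]{MM25} K.~Madapusi and S.~Mondal, \emph{Perfect $F$-gauges and finite flat group schemes}, arXiv:2509.01573.

\bibitem[Man22]{Man22} L.~Mann, \emph{A $p$-adic 6-functor formalism in rigid-analytic geometry}, thesis, Bonn, 2022.

\bibitem[Pen26]{Pen26} D.~Pentland, \emph{A prismatic Riemann--Hilbert correspondence}, arXiv:2610.20466.

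\bibitem[Sch13]{Sch13} P.~Scholze, \emph{Perfectoid spaces: a survey}, arXiv:1303.5948.

\bibitem[Sch17]{Sch17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Tem08]{Tem08} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008).

\end{thebibliography}
\end{document}
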